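\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\de{{\rm d}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sgn}{sgn}

\title{On the Critical Slowing Down of Spherical Spin Glasses\\ at the Shattering Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

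\begin{abstract}
\noindent
We determine the critical exponent for the time that Langevin dynamics needs to re-equilibrate after one step of simulated annealing, as a spherical spin glass approaches its dynamical transition $\beta_d$. This time is $(\beta_d-\beta)^{-z+o(1)}$ with $z=\frac1{2a}+\max(\frac32,\frac1{2b})$, where $a,b$ are the mode-coupling exponents. In every pure $p$-spin model, $z$ exceeds the classical relaxation exponent $\gamma=\frac1{2a}+\frac1{2b}$ by exactly one. The system thus remembers its initial energy long after the overlap with its initial configuration has vanished.
\end{abstract}

\section{Introduction and main result}

A mean-field spin glass with a random first-order transition is expected to lose ergodicity before it breaks replica symmetry. Auffinger, El Alaoui and Sellke \cite{AES} proved that a generic discontinuous breaking of replica symmetry is always preceded by a shattered phase, in which natural dynamics are exponentially slow; see also \cite{AMS}. This leaves the basic quantitative question about the transition: how fast does the time needed to reach equilibrium diverge as the shattered phase is approached?

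The time scale customarily attached to the transition is the $\alpha$-relaxation time of mode-coupling theory, over which two configurations along a stationary trajectory become orthogonal \cite{CHS,Gotze}. We show that equilibration is governed by a different exponent, and we compute it for all spherical models with a nondegenerate transition.

Let $H_N$ be the centered Gaussian process on the sphere $\Sigma_N=\{\sigma\in\mathbb R^N:|\sigma|^2=N\}$ with covariance
\[
\E H_N(\sigma)H_N(\sigma')=N\xi(\sigma\cdot\sigma'/N)\,,\qquad \xi(x)=\sum_{p\ge2}\gamma_p^2x^p\,,
\]
where $\xi\not\equiv0$ has radius of convergence larger than $1$. Let $\mu_0$ be the uniform measure and $\de\mu_\beta\propto e^{\beta H_N}\de\mu_0$ the Gibbs measure. The Langevin dynamics is
\begin{equation}\label{eq:langevin}
\de\sigma_t=\Big(\beta\,\Pi_{\sigma_t}\nabla H_N(\sigma_t)-\tfrac{N-1}{N}\sigma_t\Big)\de t+\sqrt2\,\Pi_{\sigma_t}\de B_t\,,\qquad \Pi_\sigma=I-\sigma\sigma^\top/N\,.
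\end{equation}
It is reversible for $\mu_\beta$, and we denote its semigroup by $P_t$. The dynamical inverse temperature, which is the predicted onset of shattering, is given by
\[
\beta_d^2=\inf_{q\in(0,1)}\psi(q)\,,\qquad \psi(q)=\frac{q}{(1-q)\xi'(q)}\,.
\]
We set $\psi(0)=1/\xi''(0)\in(0,\infty]$.

\begin{definition}\label{def:nondeg}
We say that $\xi$ has a \textbf{nondegenerate} dynamical transition if $\psi$ has a unique minimizer $q_d$ in $[0,1)$, with $q_d>0$ and $\psi''(q_d)>0$.
\end{definition}

This holds for every pure model $\xi(x)=x^p$ with $p\ge3$. Under the hypotheses of \cite[Theorem 1.1]{AES}, the minimum of $\psi$ is attained only at positive $q$ \cite[Section 5]{AES}; Definition~\ref{def:nondeg} further excludes ties and flat minima. Define
\begin{equation}\label{eq:ab}
\Lambda=\tfrac12\beta_d^2(1-q_d)^3\xi'''(q_d)\,,\qquad \omega(x)=\frac{\Gamma(1+x)^2}{\Gamma(1+2x)}\,,\qquad \omega(-a)=\omega(b)=\Lambda\,.
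\end{equation}
We check in Section~\ref{sec:mct} that $\Lambda\in[\frac12,1)$, with $\Lambda=\frac12$ exactly for pure models. Hence \eqref{eq:ab} determines $a\in(0,\frac12)$ and $b\in(0,1]$. We set
\begin{equation}\label{eq:z}
\gamma=\frac1{2a}+\frac1{2b}\,,\qquad z=\frac1{2a}+\max\Big(\frac32,\frac1{2b}\Big)\,.
\end{equation}

We measure equilibration by the elementary step of simulated annealing. The system starts at equilibrium at inverse temperature $\beta(1+h/\sqrt N)$ and then evolves at inverse temperature $\beta$. At this step size the two Gibbs measures are at a nontrivial total variation distance. Our first result identifies the whole relaxation curve.

\begin{theorem}\label{thm:profile}
Let $0<\beta<\beta_d$. There is a completely monotone function $\Phi_\beta$, with $\Phi_\beta(0)=\beta^2\xi(1)$, such that for all $t\ge0$ and $h\in\mathbb R$ the following limits hold in probability as $N\to\infty$:
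\begin{align}
\frac{\beta^2}{N}\,{\rm Cov}_{\mu_\beta}(H_N,P_tH_N)&\longrightarrow\Phi_\beta(t)\,,\label{eq:cov}\\
\big\|\mu_{\beta(1+h/\sqrt N)}P_t-\mu_\beta\big\|_{\rm TV}&\longrightarrow \erf\Big(|h|\sqrt{\Phi_\beta(2t)/8}\Big)\,.\label{eq:tv}
\end{align}
\end{theorem}

Proposition~\ref{prop:var} gives an exact variational formula for the Laplace transform of $\Phi_\beta$. Let $t_{\rm mix}(h,\delta)$ be the first time at which the right-hand side of \eqref{eq:tv} is at most $\delta$. Let $C_\beta(t)$ be the limit of $\sigma_t\cdot\sigma_0/N$ when $\sigma_0\sim\mu_\beta$. The $\alpha$-relaxation time and the integrated autocorrelation time of the energy are
\[
\tau_\alpha=\int_0^\infty C_\beta(t)\,\de t\,,\qquad \tau_E=\int_0^\infty\Phi_\beta(t)\,\de t\,.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $\xi$ has a nondegenerate dynamical transition, and let $\eps=1-\beta^2/\beta_d^2\downarrow0$. Then:
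\begin{enumerate}
\item $\tau_\alpha=\eps^{-\gamma+o(1)}$ and $\tau_E=\eps^{-z+o(1)}$.
\item For every $\eta>0$, $\ \liminf\Phi_\beta(\eps^{-z+\eta})\ge\beta_d^2\xi(q_d)$ and $\lim\Phi_\beta(\eps^{-z-\eta})=0$.
\item $t_{\rm mix}(h,\delta)=\eps^{-z+o(1)}$ whenever $0<\delta<\erf\big(|h|\beta_d\sqrt{\xi(q_d)/8}\big)$.
\end{enumerate}
\end{theorem}

For every pure model we have $b=1$ and $a=0.395\ldots$, so that
\[
\gamma\approx1.765\,,\qquad z=\gamma+1\approx2.765\,.
\]
Between the times $\eps^{-\gamma-\eta}$ and $\eps^{-z+\eta}$, the configuration is nearly orthogonal to its starting point, while the correlation coefficient of the two energies is still at least $q_d^p-o(1)$. In general $z>\gamma$ if and only if $b>\frac13$, that is, $\Lambda<\omega(\frac13)=0.883\ldots$

The mechanism is a thermal bottleneck. Informally, the slow degrees of freedom have a heat capacity of order one, and they exchange heat with the bath only through motions on shorter time scales. The variational formula turns this into an electrical network indexed by time lags. The lags of order $t$ form a resistor of resistance about $t/|C_\beta(t)-q_d|^3$, where $|C_\beta(t)-q_d|$ is cut off below at $\sqrt\eps$. When $b>\frac13$ the largest resistor is in the middle of the plateau of $C_\beta$, at $t=\eps^{-1/(2a)}$, and its resistance is $\eps^{-1/(2a)-3/2}$.

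\paragraph{Earlier work}
The limiting dynamical equations are due to \cite{CHS,CK}. They were established for independent initial conditions in \cite{BDG,DGM}, and for Gibbs initial conditions by Dembo and Subag \cite{DS}, whose theorem we use. The exponents $a,b,\gamma$ are those of G\"otze's theory \cite{Gotze}, and the equation for $C_\beta$ was studied rigorously in \cite{GS}. We claim no novelty for their values, but we prove in Section~\ref{sec:mct} the asymptotics that we need. The review \cite{BCKM} notes that the equilibration time is at least $\tau_\alpha$. Additional time scales after a quench were investigated numerically and heuristically in \cite{KL,AL}, and the picture of heat flowing between time scales comes from \cite{CKP}. We are not aware of an earlier prediction of the exponent $z$. Spectral gap estimates and annealing guarantees at higher temperatures appear in \cite{GJ,HMRW}. For the continuous transition of the Sherrington--Kirkpatrick model, the mixing exponent at criticality was determined in \cite{OAI}.

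\begin{remark}\label{rem:warm}
The lower bound applies to general notions of mixing from warm starts. Condition $\mu_\beta$ on the event $H_N>N\beta\xi(1)$. By Lemma~\ref{lem:clt}, this initial law has density at most $2+o_N(1)$, and its total variation distance from $\mu_\beta$ at time $t$ is at least
\[
\tfrac12\int\big(P_t\sgn(H_N-N\beta\xi(1))\big)^2\de\mu_\beta-o_N(1)=\frac1\pi\arcsin\frac{\Phi_\beta(2t)}{\Phi_\beta(0)}-o_N(1)\,.
\]
This stays bounded away from zero until time $\eps^{-z+\eta}$. For the same reason, a weak Poincar\'e inequality ${\rm Var}_{\mu_\beta}f\le K\int|\nabla f|^2\de\mu_\beta+o_N(1)\|f\|_\infty^2$ requires $K\ge\eps^{-z+o(1)}$.

Our matching upper bound concerns the annealing step and the energy. We conjecture, but do not prove, that it holds for all warm starts. We do not treat the uniform initial condition or Ising spins, and $N\to\infty$ is always taken first.
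\end{remark}

\section{Technical Preliminaries}\label{sec:prelim}

Fix $0<\beta<\beta_d$ and write $H=\beta H_N$, $\nu=\beta^2\xi$. Then
\begin{equation}\label{eq:hightemp}
\nu'(q)<\frac q{1-q}\quad\text{for all }q\in(0,1)\,,\qquad \nu''(0)<1\,.
\end{equation}
We drop the subscript from $C_\beta$ and $\Phi_\beta$. Brackets $\la\cdot\ra$ denote expectation given $H$, over samples from $\mu_\beta$ and the dynamics. Hats denote Laplace transforms.

\paragraph{The planted model}
Let $\P$ be the original law of $H$. For $\theta\in(0,1]$, let $\P_\theta$ be the law under which $\sigma_0\sim\mu_0$ and
\[
H=\tilde H+\theta k\,,\qquad k(\sigma)=N\nu(\sigma\cdot\sigma_0/N)\,,
\]
where $\tilde H\sim\P$ is independent of $\sigma_0$. The density of $(H,\sigma_0)$ with respect to $\P\otimes\mu_0$ is $\exp(\theta H(\sigma_0)-\theta^2N\nu(1)/2)$. Thus $\sigma_0\sim\mu_{\theta\beta}$ given $H$. The dynamics \eqref{eq:langevin} is always started from $\sigma_0$ and run with $\beta H_N=H$. We put
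\[
Y(\sigma)=\frac{H(\sigma)-N\nu(1)}{\sqrt N}\,.
\]
Under $\P_1$, the value of $Y$ at a Gibbs sample has law $N(0,\nu(1))$.

We need ordinary contiguity, which is stronger than the exponential version used in \cite{AES,AMS}. The proof combines the replica-symmetric bound on the Franz--Parisi potential, as in those papers, with a convexity argument of Talagrand \cite{TalBook}.

\begin{lemma}\label{lem:contig}
Let $\cR$ be the normalized overlap of two independent samples from $\mu_\beta$. Then $\E_1(N\cR^2)^n=O(1)$ for each $n$. Moreover, for each $\theta\in(0,1]$ the laws of $H$ under $\P$ and $\P_\theta$ are mutually contiguous.
\end{lemma}

\begin{proof}
It suffices to treat $\theta=1$, since $\beta$ may be replaced by $\theta\beta$. We take $\sigma_0$ as one of the two samples. The likelihood ratio for $H$ is $L=\int e^{H-N\nu(1)/2}\de\mu_0$, and $\E_1[1/L]=1$.

On the slice $\{\sigma\cdot\sigma_0=qN\}$, the process $\tilde H$ is, up to an additive constant of order $\sqrt N$, a spherical model with mixture $\nu_q(s)=\nu(q^2+(1-q^2)s)-\nu(q^2)$. The linear term acts as an external field. By the Crisanti--Sommers formula \cite{Tal06,Chen}, its limiting free energy is at most $\frac12[\nu_q(1)-\nu_q(s)+\frac s{1-s}+\log(1-s)]$ for every $s\in[0,1)$. Choose $s=|q|/(1+|q|)$ and add $\nu(q)+\frac12\log(1-q^2)-\frac12\nu(1)$. The contribution of the slice to $L$ then has exponential rate at most
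\[
\tfrac12\big[\nu(|q|)+|q|+\log(1-|q|)\big]\,,
\]
which is negative for $q\ne0$ by \eqref{eq:hightemp}. Fix $\delta>0$. By Gaussian concentration and the Lipschitz continuity of $\tilde H$ (see \eqref{eq:norm} below), the overlaps $|q|>\delta$ contribute at most $e^{-cN}$ to $L$, with probability $1-e^{-cN}$. Since $\P_1(L\le x)\le x$, we get $\P_1(|\cR|>\delta)\le e^{-c'N}$. For $\delta$ small, $\nu''(0)<1$ gives
\begin{equation}\label{eq:firstmoment}
\E_1\big[L\,(N\cR^2)^n\mathbf 1_{|\cR|\le\delta}\big]=\int_{|\cR|\le\delta}(N\cR^2)^ne^{N\nu(\cR)}\de\mu_0=O(1)\,.
\end{equation}
Cauchy--Schwarz and $\E_1[1/L]=1$ now give the moment bound.

The case $n=0$ of \eqref{eq:firstmoment} shows that $L$ is tight under $\P_1$, which is one direction of contiguity. For the other, view $\log L$ as a convex function of the standard Gaussian coefficients of $H$. Its squared gradient is $N\la\nu(\cR)\ra\le\nu(1)\la N\cR^2\ra$. For large $K$, the set $S=\{K^{-1}\le L\le K,\ |\nabla\log L|\le K\}$ has $\P_1(S)\ge\frac12$, and hence $\P(S)\ge\frac1{2K}$. By convexity, $\log L\ge-\log K-K\,{\rm dist}(\cdot,S)$. Gaussian isoperimetry then shows that $1/L$ is tight under $\P$.
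\end{proof}

\paragraph{The dynamical equations}
We use the standard fact that, for some $r>1$,
\begin{equation}\label{eq:norm}
\mathsf N=\max_{0\le j\le3}\ \sup_{|\sigma|\le r\sqrt N}N^{j/2-1}\|\nabla^j\tilde H(\sigma)\|_{\rm op}
\end{equation}
has all exponential moments bounded uniformly in $N$, and is $O(1)$ with probability $1-e^{-cN}$; see \cite[Appendix C]{BSZ} and apply Gaussian concentration.

\begin{proposition}[\cite{DS}]\label{prop:ds}
Under $\P_\theta$, for $t\ge s\ge0$, we have in $L^2$
\[
\frac{\sigma_t\cdot\sigma_s}N\to C_\theta(t,s)\,,\qquad \frac{\sigma_t\cdot B_s}N\to\sqrt2\int_0^sR_\theta(t,u)\,\de u\,,\qquad \frac{H(\sigma_t)}N\to e_\theta(t)\,.
\]
Omit the subscript $\theta$ and set $M=\nu'(C)$, $F=\nu''(C)$, $\Sigma=FR$. The functions $C,R$ are continuous, and continuously differentiable in their first argument, on $\{t\ge s\}$. With $C$ extended symmetrically, they are the unique such solution of $C(s,s)=R(s,s)=1$ and
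\begin{align}
\partial_tR(t,s)&=-\kappa(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,\de u\,,\label{eq:R}\\
\partial_tC(t,s)&=-\kappa(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,\de u+\int_0^sM(t,u)R(s,u)\,\de u+\theta M(t,0)C(s,0)\,,\label{eq:C}\\
\kappa(t)&=1+\int_0^t(\Sigma C+MR)(t,u)\,\de u+\theta M(t,0)C(t,0)\,.\notag
\end{align}
Finally, $e_\theta(t)=\int_0^t(MR)(t,u)\,\de u+\theta\nu(C(t,0))$.
\end{proposition}

\begin{proof}
This is \cite[Definition 1.5, Theorem 1.8(a), Proposition 1.10]{DS} with time rescaled by a factor of two, up to two modifications.

First, \cite{DS} considers a process $x_t\in\mathbb R^N$ confined by a radial potential, whose strength tends to infinity after $N$. In that limit $K_t=|x_t|^2/N\to1$ locally uniformly. The projection $y_t=x_t/\sqrt{K_t}$ satisfies
\[
\de y_t=K_t^{-1/2}\Pi_{y_t}\big(\nabla H(x_t)\de t+\sqrt2\,\de B_t\big)-K_t^{-1}\tfrac{N-1}Ny_t\,\de t\,.
\]
Comparing with \eqref{eq:langevin}, Gronwall's inequality and \eqref{eq:norm} give $|x_t-\sigma_t|^2/N\to0$ in probability in the same limit.

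Second, \cite{DS} works under $\P$ with $\sigma_0\sim\mu_{\theta\beta}$. Lemma~\ref{lem:contig} transfers the convergence to $\P_\theta$. It holds in $L^2$ because the three observables have bounded moments.
\end{proof}

Realize all the $\P_\theta$ with the same $(\sigma_0,\tilde H,B)$.

\begin{lemma}\label{lem:diff}
The limits in Proposition~\ref{prop:ds} may be differentiated in $\theta$ at $\theta=1$, and the derivatives converge in $L^2$.
\end{lemma}

\begin{proof}
For $j=1,2$, the $j$-th spatial derivative of the drift in \eqref{eq:langevin} has norm $O((1+\mathsf N)N^{(1-j)/2})$. That of the diffusion coefficient has norm $O(N^{-j/2})$, as a map into Hilbert--Schmidt matrices. The drift is affine in $\theta$, with a coefficient of size $O(\sqrt N)$ and Lipschitz constant $O(1)$. Differentiate \eqref{eq:langevin} twice in $\theta$ and apply Gronwall's inequality given $\tilde H$. This shows that $|\partial_\theta^j\sigma_t|/\sqrt N$ has bounded moments for $j=1,2$. So each of the three observables has a second $\theta$-derivative bounded in $L^2$. Its difference quotients therefore approximate its derivative uniformly in $N$.
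\end{proof}

\paragraph{Linear response}
Define $\Phi(t)=\partial_\theta e_\theta(t)|_{\theta=1}$. The derivative of the logarithm of the planted density at $\theta=1$ is $\sqrt N\,Y(\sigma_0)$. Lemma~\ref{lem:diff} therefore gives
\[
\Phi(t)=\lim_{N\to\infty}\E_1[Y(\sigma_0)Y(\sigma_t)]\,.
\]
The process is stationary and reversible under $\P_1$. Hence $C_1(t,s)=C(t-s)$, and both $C$ and $\Phi$ are completely monotone. From now on, functions of one time variable refer to equilibrium:
\[
R=-C'\,,\qquad M=\nu'(C)\,,\qquad F=\nu''(C)\,,\qquad \Sigma=FR=-M'\,,\qquad \kappa=1+\nu'(1)\,.
\]

\begin{lemma}\label{lem:Q}
We have
\begin{equation}\label{eq:mct}
C=R+M*R\,,\qquad R'=-\kappa R+\Sigma*R\,,\qquad C(0)=R(0)=1\,,
\end{equation}
where $*$ is convolution on $[0,\infty)$. Moreover
\begin{equation}\label{eq:PhiQ}
\Phi(t)=\nu(C(t))+\int_0^tM(t-u)Q(t,u)\,\de u\,,
\end{equation}
where $Q$ is a bounded function on $\{t\ge s\ge0\}$ satisfying $Q(s,s)=0$ and
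\begin{multline}\label{eq:Q}
\partial_tQ(t,s)+\kappa Q(t,s)-\int_s^t\Sigma(t-u)Q(u,s)\,\de u\\
=M(t)R(s)+\int_0^s\big[F(t-u)R(s-u)Q(t,u)-M(t-u)\partial_sQ(s,u)\big]\de u\,.
\end{multline}
\end{lemma}

\begin{proof}
We first work at a general $\theta$, in the notation of Proposition~\ref{prop:ds}. Let $G(t,s)=1-C(t,s)-\int_s^tR(t,u)\de u$. By \eqref{eq:R} and \eqref{eq:C},
\[
\partial_tG+\kappa(t)G-\int_s^t\Sigma(t,u)G(u,s)\,\de u=S(t,s)\,,
\]
where
\[
S(t,s)=\kappa(t)-1-\int_s^t\Sigma(t,u)\de u-\int_0^s\big[\Sigma(t,u)C(s,u)+M(t,u)R(s,u)\big]\de u-\theta M(t,0)C(s,0)\,.
\]
Thus $G(t,s)=\int_s^tR(t,r)S(r,s)\de r$. The function $S$ is continuously differentiable in $s$ and vanishes on the diagonal. So $Q_\theta:=-\partial_sG=\partial_sC-R$ exists, vanishes on the diagonal, and solves the same equation as $G$ with source
\[
-\partial_sS=M(t,s)+\int_0^s\big[\Sigma(t,u)\partial_sC(s,u)+M(t,u)\partial_sR(s,u)\big]\de u+\theta M(t,0)\partial_sC(s,0)\,.
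\]
Substitute $R(\cdot,u)=\partial_uC(\cdot,u)-Q_\theta(\cdot,u)$. The terms of the integrand without $Q_\theta$ equal $\partial_u[M(t,u)\partial_sC(s,u)]$, and $\partial_sC(s,u)\to-1$ as $u\uparrow s$. Therefore
\[
-\partial_sS=-(1-\theta)M(t,0)\partial_sC(s,0)-\int_0^s\big[F(t,u)Q_\theta(t,u)\partial_sC(s,u)+M(t,u)\partial_sQ_\theta(s,u)\big]\de u\,.
\]
We obtain a linear Volterra equation for $V=\partial_tQ_\theta$. On a bounded time interval it is a contraction in the norm $\sup e^{-K(t+s)}|V(t,s)|$ for large $K$. Its coefficients are continuous in $\theta$, by Gronwall's inequality for \eqref{eq:R}--\eqref{eq:C}, and its forcing term is proportional to $1-\theta$.

It follows that $Q_1=0$, so $R_1(t,s)=-C'(t-s)$ and $\kappa(t)=\kappa$. Equations \eqref{eq:R} and \eqref{eq:C} at $s=0$ then give \eqref{eq:mct}. It also follows that $Q_\theta/(1-\theta)$ converges, as $\theta\uparrow1$, to a solution $Q$ of \eqref{eq:Q}. Formula \eqref{eq:PhiQ} comes from
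\[
e_\theta(t)=\nu(1)-(1-\theta)\nu(C(t,0))-\int_0^t(MQ_\theta)(t,u)\,\de u\,.
\]

It remains to bound $Q$; the argument is a linearized form of that in \cite{CDK}. For $s<s'\le t$ let
\[
X=N^{-1}\sigma_t\cdot\big(\sigma_{s'}-\sigma_s-(B_{s'}-B_s)/\sqrt2\big)\,.
\]
Then $\E_\theta X\to\int_s^{s'}Q_\theta(t,u)\de u$. By Lemma~\ref{lem:diff}, $\int_s^{s'}Q(t,u)\de u=-\lim\E_1[\sqrt N\,Y(\sigma_0)X]$. Write $f_u=\sqrt NP_uY$ and $g_u^i=P_{t-u}x_i$, where $x_i$ is the $i$-th coordinate, and let $\nabla$ be the spherical gradient. Reversibility gives
\[
\frac{\de}{\de u}\big\la f_0(\sigma_0)\sigma_{u,i}\sigma_{t,i}\big\ra=\frac{\de}{\de u}\la f_ux_ig^i_u\ra=\la f_u\nabla x_i\cdot\nabla g_u^i\ra-\la g_u^i\nabla x_i\cdot\nabla f_u\ra\,.
\]
By It\^o's formula, the Brownian term of $X$ cancels the first term on the right. Hence
\[
-\big\la f_0(\sigma_0)X\big\ra=\frac1N\int_s^{s'}\la g_u\cdot\nabla P_uH\ra\,\de u\,.
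\]
We have $|g_u|^2\le N$, and $\E_1\la|\nabla P_uH|^2\ra\le\E_1\la|\nabla H|^2\ra\le N\nu'(1)$. So $|Q|\le\sqrt{\nu'(1)}$.
\end{proof}

We record some consequences. The functions $R$, $M$ and $\Sigma$ are completely monotone, hence convex and log-convex. By \eqref{eq:mct}, $|R'|\le\kappa R$, so $R(t)\ge e^{-\kappa t}$. Letting $t\to\infty$ in \eqref{eq:mct} gives $C(\infty)=(1-C(\infty))\nu'(C(\infty))$, and so $C(\infty)=0$ by \eqref{eq:hightemp}.

\section{Proof of Theorem~\ref{thm:profile}}

Given $H$, draw $y\sim\mu_\beta$ and run $n$ independent copies $y^1_s,\dots,y^n_s$ of the dynamics from $y$ for time $t$. Let $\mathbf Y=(Y(y^1_t),\dots,Y(y^n_t))$. Let $\Gamma_{ii}=\nu(1)$, and $\Gamma_{ij}=\Phi(2t)$ for $i\ne j$.

\begin{lemma}\label{lem:clt}
The conditional law of $\mathbf Y$ given $H$ converges weakly to $N(0,\Gamma)$, in probability under both $\P_1$ and $\P$.
\end{lemma}

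\begin{proof}
By Lemma~\ref{lem:contig} we may work under $\P_1$. We use Stein's method. For $\varphi(x)=\cos(w\cdot x+c)$, put
\[
\Psi(x)=x_1\varphi(x)-\sum_j\Gamma_{1j}\partial_j\varphi(x)\,,\qquad U=\la\Psi(\mathbf Y)\ra\,.
\]
By reversibility, we can generate $\mathbf Y$ by taking $y^1_t=\sigma_0$, running for time $t$ to obtain $y$, and then running the other $n-1$ branches. With this realization $\E_1U^2=\E_1[U\Psi(\mathbf Y)]$.

Since $Y(\sigma_0)=\tilde H(\sigma_0)/\sqrt N$, Gaussian integration by parts gives $\E_1[Y(\sigma_0)X]=N^{-1/2}\E_1[\partial_\theta X]$. Apply this to $X=U\varphi(\mathbf Y)$. For $j\ge2$, the point $y^j_t$ is the time $2t$ position of a trajectory started at $\sigma_0$. So Lemma~\ref{lem:diff} gives $N^{-1/2}\partial_\theta\mathbf Y_j\to\Gamma_{1j}$ in $L^2$, and this is an identity for $j=1$. Thus
\[
\E_1U^2=N^{-1/2}\E_1[\varphi(\mathbf Y)\,\partial_\theta U]+o(1)\,.
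\]
To compute $\partial_\theta U$, use a fresh copy of the $n$ trajectories, independent of $\sigma_0$ given $H$. Girsanov's formula gives
\[
\partial_\theta U=\Big\la\Psi(\mathbf Y)\Big(k(y)-\la k\ra+\frac1{\sqrt2}\sum_j\int_0^t\nabla k(y^j_s)\cdot\de B^j_s\Big)\Big\ra+\frac1{\sqrt N}\sum_j\big\la\partial_j\Psi(\mathbf Y)\,k(y^j_t)\big\ra\,.
\]
Each $y_s^j$ is a Gibbs sample, and $|k|+|\nabla k|^2=O(N\cR^2)$, where $\cR$ is the overlap with $\sigma_0$. By Lemma~\ref{lem:contig}, $\E_1|\partial_\theta U|=O(1)$. Hence $U\to0$ in $L^2$.

By symmetry in the branches, $\chi(w)=\la e^{iw\cdot\mathbf Y}\ra$ satisfies $\nabla\chi(w)+\chi(w)\Gamma w\to0$ in $L^2$ for each $w$, with locally uniform bounds. Integrating along rays gives $\chi(w)\to e^{-w\cdot\Gamma w/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
We work under $\P_1$ and conclude by contiguity. The limit \eqref{eq:cov} follows from Lemma~\ref{lem:clt} with $n=2$ and time $t/2$, because $\E_1\la Y^4\ra$ is bounded.

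The density of $\mu_{\beta(1+h/\sqrt N)}P_t$ with respect to $\mu_\beta$ is $P_te^{hY}/\la e^{hY}\ra$. Let $Z\sim N(0,\Phi(2t))$ and $Z'\sim N(0,\nu(1)-\Phi(2t))$ be independent. For bounded continuous $\varphi$ and every $n$, Lemma~\ref{lem:clt} gives
\[
\big\la(P_t\varphi(Y))^n\big\ra=\Big\la\prod_{j\le n}\varphi(\mathbf Y_j)\Big\ra\longrightarrow\E\big[\E[\varphi(Z+Z')\mid Z]^n\big]\,.
\]
So the law of $P_t\varphi(Y)$ under $\mu_\beta$ converges to that of $\E[\varphi(Z+Z')\mid Z]$. Take $\varphi(x)=\min(e^{hx},K)$ and let $K\to\infty$, using $\E_1\la e^{2hY}\ra=e^{2h^2\nu(1)}$. The density then converges in law to $\exp(hZ-h^2\Phi(2t)/2)$. The total variation distance converges to $\E(1-e^{hZ-h^2\Phi(2t)/2})_+$, which is the right-hand side of \eqref{eq:tv}.
\end{proof}

\section{A variational formula for the energy autocorrelation}

Write $M(t)=\int e^{-rt}m(\de r)$, where $m$ is a positive measure with finite second moment. For $x>0$ let
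\[
\rho(x)=1/\hat R(x)=x+\kappa-\hat\Sigma(x)\in[1,\,x+\kappa]\,.
\]
For $\lambda>0$ define the kernels
\[
j(t)=\int r\rho(r+\lambda)e^{-(r+\lambda/2)t}m(\de r)\,,\qquad J(s,t)=j(|t-s|)-j(t+s)\ge0\,,
\]
and the functionals
\begin{align*}
\ell_\lambda(f)&=\int_0^\infty e^{-\lambda t}MRf\,\de t\,,\qquad\qquad
\cH_\lambda(f)=\int\rho(r+\lambda)\Big(\int_0^\infty e^{-(r+\lambda)t}Rf\,\de t\Big)^2m(\de r)\,,\\
\cD_\lambda(f)&=\int_0^\infty e^{-\lambda t}R^2f'^2\,\de t+\iint_{0<s<t}e^{-\lambda(s+t)/2}J(s,t)R(s)R(t)\big(f(t)-f(s)\big)^2\de s\,\de t\,.
\end{align*}
In the picture of the introduction, $f$ is a temperature profile over time lags, $\cD_\lambda$ measures conduction, and $\cH_\lambda$ measures heat capacity.

\begin{proposition}\label{prop:var}
For all $0<\beta<\beta_d$ and $\lambda>0$,
\begin{equation}\label{eq:var}
\hat\Phi(\lambda)=\int_0^\infty e^{-\lambda t}\nu(C(t))\,\de t+\sup_f\big\{2\ell_\lambda(f)-\cD_\lambda(f)-\lambda\cH_\lambda(f)\big\}\,,
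\end{equation}
where the supremum is over bounded Lipschitz functions on $[0,\infty)$ with $f(0)=0$.
\end{proposition}

\begin{proof}
Let $v(t)=\int_0^\infty e^{-\lambda s}Q(s+t,s)\de s$. This function is bounded and $v(0)=0$. By \eqref{eq:PhiQ}, the second term of \eqref{eq:var} should equal $\int_0^\infty e^{-\lambda t}Mv\,\de t$.

Replace $t$ by $s+t$ in \eqref{eq:Q} and integrate against $e^{-\lambda s}\de s$. For the last term, use
\[
\int_0^sM(s+t-u)\partial_sQ(s,u)\de u=\frac{\de}{\de s}\int_0^sM(s+t-u)Q(s,u)\de u+\int_0^s\Sigma(s+t-u)Q(s,u)\de u\,.
\]
Since $Q$ is bounded, we get, in the sense of distributions,
\[
v'+\kappa v-\Sigma*v+\int_0^\infty e^{-\lambda s}(\Sigma+\lambda M)(t+s)v(s)\,\de s=\int_0^\infty e^{-\lambda s}R(s)(Fv+M)(t+s)\,\de s\,.
\]
In particular $v'$ is bounded. Let a tilde denote multiplication by $e^{-\lambda t/2}$, and let $\cA\phi=\phi'+(\kappa+\lambda/2)\phi-\tilde\Sigma*\phi$. Then $\tilde v\in H^1_0(0,\infty)$, and
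\begin{equation}\label{eq:v}
\cA\tilde v(t)+\int_0^\infty(\tilde\Sigma+\lambda\tilde M)(t+s)\tilde v(s)\,\de s=\int_0^\infty\tilde R(s)(F\tilde v+\tilde M)(t+s)\,\de s\,.
\end{equation}

We symmetrize this equation by pairing it with $\cA\phi$ in $L^2(0,\infty)$, for $\phi\in H^1_0$. The Laplace symbol of $\cA$ is $\rho(\cdot+\lambda/2)$, so $\tilde R*\cA\phi=\phi$. The result is $\mathsf a(\tilde v,\phi)=(\tilde M,\phi)$, where $\mathsf a$ is the continuous symmetric form on $H^1_0$ given by
\[
\mathsf a(\phi,\phi)=\|\cA\phi\|^2-\int_0^\infty F\phi^2\,\de t+\int(r+\lambda)\rho(r+\lambda)\,\hat\phi(r+\lambda/2)^2\,m(\de r)\,.
\]
Extend functions by zero to the real line. Since $\tilde\Sigma(t)=\int re^{-(r+\lambda/2)t}m(\de r)$ for $t>0$, composing convolution operators gives
\[
\cA^*\cA\phi=-\phi''+c\phi-\int j(|\cdot-s|)\phi(s)\,\de s\,,\qquad c=(\kappa+\lambda/2)^2+2\Sigma(0)\,.
\]
Splitting the factor $r+\lambda$ in the last term of $\mathsf a$, we find
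\begin{equation}\label{eq:form}
\mathsf a(\phi,\phi)=\int_0^\infty\big[\phi'^2+(c-F)\phi^2\big]\de t-\int_0^\infty\!\!\int_0^\infty J(s,t)\phi(s)\phi(t)\,\de s\,\de t+\lambda\cH_\lambda(\phi/\tilde R)\,.
\end{equation}

The key point is that $\tilde R$ is a positive zero mode of the first two terms. Indeed $\cA\tilde R=\delta_0$ on the line, so $\cA^*\cA\tilde R=0$ on $(0,\infty)$. Also $\rho\hat R=1$ gives $\int_0^\infty j(t+s)\tilde R(s)\de s=\tilde\Sigma(t)=F(t)\tilde R(t)$. Together these say that
\[
-\tilde R''+(c-F)\tilde R-\int_0^\infty J(s,\cdot)\tilde R(s)\,\de s=0\qquad\text{on }(0,\infty)\,.
\]
Put $\phi=\tilde Rf$ in \eqref{eq:form}, and subtract the last identity integrated against $\tilde Rf^2$. This gives
\[
\mathsf a(\tilde Rf,\tilde Rf)=\cD_\lambda(f)+\lambda\cH_\lambda(f)\,.
\]
The functions $\tilde Rf$ are dense in $H^1_0$, so $\mathsf a$ is nonnegative. Consequently
\[
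(\tilde M,\tilde v)=\sup_f\big\{2(\tilde M,\tilde Rf)-\mathsf a(\tilde Rf,\tilde Rf)\big\}\,,
\]
which is \eqref{eq:var}.
\end{proof}

We will use three elementary bounds. First, Cauchy--Schwarz and $\rho\hat R=1$ give
\begin{equation}\label{eq:Hbound}
\cH_\lambda(f)\le\int_0^\infty e^{-\lambda t}MRf^2\,\de t\,.
\end{equation}
Second, for $s<t$, using $\rho\ge1$ and $e^{rs}-e^{-rs}\ge2rs$,
\begin{equation}\label{eq:Jlower}
e^{-\lambda(s+t)/2}J(s,t)=\int r\rho(r+\lambda)e^{-(r+\lambda)t}\big(e^{rs}-e^{-(r+\lambda)s}\big)m(\de r)\ge2se^{-\lambda t}M''(t)\,.
\end{equation}
Third, for $\lambda\le1$ and a constant $K$ depending only on $\xi$,
\begin{equation}\label{eq:jupper}
j\le(\kappa+1)\Sigma-\Sigma'\le KR\,.
\end{equation}

\section{The mode-coupling equation near $\beta_d$}\label{sec:mct}

From now on $\xi$ is nondegenerate, $q=q_d$, and $\eps=1-\beta^2/\beta_d^2$ is small. Implicit constants in $\lesssim$ and $\asymp$ do not depend on $\eps$. We write $X\lessapprox X'$ if $X\le\eps^{-o(1)}X'$ uniformly in all other variables, and $X\approx X'$ if this holds in both directions.

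Let $W(c)=c-(1-c)\nu'(c)$. At $\eps=0$ we have $W(q)=W'(q)=0$, that is, $\nu'(q)=\frac q{1-q}$ and $\nu''(q)=(1-q)^{-2}$. Also $W''(q)=2(1-\Lambda)(1-q)^{-2}$, so nondegeneracy gives $\Lambda<1$.

To bound $\Lambda$ from below, let the random integer $n$ equal $p-1$ with probability proportional to $p\gamma_p^2q^{p-1}$. Then $\E n=1/(1-q)$ and
\[
2\Lambda=\frac{\E[n(n-1)]}{\E n\,(\E n-1)}\ge1\,,
\]
with equality only for pure models. The function $\omega$ increases from $0$ to $1$ on $(-\frac12,0]$ and decreases on $[0,\infty)$, with $\omega(1)=\frac12$. So $a$ and $b$ are well defined.

Nondegeneracy also gives, for $c\in[0,1]$ and as $(\eps,x)\to0$ respectively,
\begin{equation}\label{eq:W}
W(c)\asymp c\big(\eps+(c-q)^2\big)\,,\qquad W(q+x)=(1+o(1))\Big[q\eps+\frac{(1-\Lambda)x^2}{(1-q)^2}\Big]\,.
\end{equation}
Put $g=C-q$ and $T_1=\eps^{-1/(2a)}$, and define $T$ by $C(T)=q/2$.

\begin{proposition}\label{prop:mct}
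For fixed $y$,
\begin{equation}\label{eq:gasymp}
g(\eps^{-y})=\begin{cases}\eps^{ay+o(1)}&\text{if }0<y<\frac1{2a}\,,\\[2pt] -\eps^{\frac12-b(y-\frac1{2a})+o(1)}&\text{if }\frac1{2a}<y<\gamma\,.\end{cases}
\end{equation}
Moreover $\tau_\alpha\asymp T\approx\eps^{-\gamma}$, and
\begin{equation}\label{eq:tail}
R(t)\gtrsim C(t)^2/T\qquad\text{for }t\ge T\,.
\end{equation}
\end{proposition}

\begin{proof}
We compare $g$ with power laws at a first point of contact. Define the symmetric bilinear form
\[
\cB_t(u,v)=\iint_{s,r<t<s+r}u'(s)v'(r)\,\de s\,\de r=\int_0^t(-u'(s))\big(v(t-s)-v(t)\big)\de s\,,
\]
and write $\cB_t(u)=\cB_t(u,u)$. If $u\le v$ on $(0,t]$ are nonincreasing and $u(t)=v(t)$, then $\cB_t(u)\le\cB_t(u,v)\le\cB_t(v)$. A Beta integral gives $\cB_t(s\mapsto s^x)=(1-\omega(x))t^{2x}$ for $x>-\frac12$.

The first equation in \eqref{eq:mct} reads
\[
W(C(t))=R(t)+\cB_t(C,M)\,.
\]
One of the two variables in the double integral exceeds $t/2$, so
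\begin{equation}\label{eq:crude}
W(C(t))\lesssim R(t/2)A(t)\,,\qquad A(t):=1+\int_0^tsR(s)\,\de s=1+\int_0^t\big(g(s)-g(t)\big)\de s\,.
\end{equation}
Since $F$ is nonincreasing and $|R'|\le\kappa R$, we also have, for $t\ge t_0$,
\[
F(t)\cB_t(g)\le W(C(t))\le F(t_0)\cB_t(g)+K(t_0)R(t)\,.
\]
As $\eps\downarrow0$, $(C,R)$ converges locally uniformly to the solution of \eqref{eq:mct} at $\beta_d$. That solution satisfies $W(C(t))\ge R(t)>0$ and tends to a zero of $W$. So it stays above $q$ and tends to $q$. Thus $F(t_0)$ is close to $(1-q)^{-2}$ if $t_0$ is large and $\eps$ is small.

Combining this with \eqref{eq:W}, for each $\zeta>0$ there are $\delta,K>0$ with the following property. If $\eps$ is small, $t\ge K$ and $|g(t)|\le\delta$, then
\begin{align}
\cB_t(g)&\ge(1-\Lambda-\zeta)g(t)^2-KR(t)\,,\label{eq:lo}\\
\cB_t(g)&\le(1-\Lambda+\zeta)g(t)^2\qquad\text{provided }|g(t)|\ge K\sqrt\eps\,.\label{eq:up}
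\end{align}
Below, $\zeta$ is chosen small after the trial exponent $x$. We repeatedly use $R(t)\le2(g(t/2)-g(t))/t$.

\smallskip
\emph{Step 1: approaching the plateau.}
Let $0<x<a$. We claim that $g(t)<K_1t^{-x}$ for all $t>0$, if $K_1$ is large. A first contact time $t$ would satisfy $t\ge K_1^{1/x}$, so that $t\ge K$ and $0<g(t)\le\delta$. There $\cB_t(g)\le(1-\omega(-x))g(t)^2$ and $R(t)\le2g(t)/t\le2g(t)^2/K_1$. This contradicts \eqref{eq:lo}, since $\omega(-x)>\Lambda$.

Let $a<x<\frac12$. We claim that $g(t)>K_1^{-1}(1+t)^{-x}$ as long as the right-hand side is at least $K\sqrt\eps$. If $K_1$ is large and $\eps$ is small, a first contact time exceeds any prescribed constant. There $\cB_t(g)\ge(1-\omega(-x)-\zeta)g(t)^2$. This contradicts \eqref{eq:up}, since $\omega(-x)<\Lambda$. The first line of \eqref{eq:gasymp} follows.

\smallskip
\emph{Step 2: crossing the plateau.}
Fix $\eta>0$ and $K_2>0$, and let $t_2=T_1\eps^{-\eta}$. We claim that $g(t_2)\le-K_2\sqrt\eps$ for small $\eps$. By Step 1,
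\begin{equation}\label{eq:gplus}
g(t)\le\sqrt\eps\quad\text{and}\quad\int_0^tg_+\le t\sqrt\eps\qquad\text{for }t\ge T_1\eps^{-\eta/2}\,.
\end{equation}
If the claim fails, then $g$ varies by $O(\sqrt\eps)$ over the $\asymp\log(1/\eps)$ dyadic intervals between $T_1\eps^{-\eta/2}$ and $t_2$. So for some $t$ in this range, $R(t/2)=o(\sqrt\eps/t)$ and $A(t)\lesssim t\sqrt\eps$. Then \eqref{eq:crude} gives $W(C(t))=o(\eps)$, contradicting \eqref{eq:W}.

\smallskip
\emph{Step 3: leaving the plateau.}
Let $x>b$ and $t_1=T_1\eps^{\eta}$. We claim that $g(t)>-K\sqrt\eps\,(t/t_1)^x$ as long as the right-hand side is at least $-\delta$. By Step 1, $g>0$ on $[0,t_1]$. So at a first contact time we would have $|g(t)|\ge K\sqrt\eps$ and $\cB_t(g)\ge(1-\omega(x))g(t)^2$. This contradicts \eqref{eq:up}.

Let $0<x<b$ and $u(t)=\sqrt\eps\,((t/t_2)^x-1)$. We claim that $g(t)<-u(t)$ for $t\ge t_2$, as long as $u(t)\le\delta$. At a first contact time $t>t_2$, Step 2 gives $u(t)\ge K_2\sqrt\eps$. In particular $t\ge2t_2$ if $K_2\ge1$. On $[0,t]$ we have $g\le g_+-u$, with equality at $t$. Since $g_+$ vanishes on $[t/2,t]$, we have $\cB_t(g_+)=0$. Using \eqref{eq:gplus},
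\[
\cB_t(g)\le\cB_t(u)+2\int_0^tu'(s)g_+(t-s)\,\de s\le\big(1-\omega(x)+O(1/K_2)\big)u(t)^2\,.
\]
Also $R(t)\le2u(t)/t=o(u(t)^2)$, because $T_1\sqrt\eps\to\infty$. For large $K_2$ this contradicts \eqref{eq:lo}.

Letting $x\to b$ and $\eta\to0$ proves the second line of \eqref{eq:gasymp}. It also shows that, for each $\eta>0$, there is $\delta>0$ with $C(\eps^{-\gamma-\eta})\le q-\delta$ for small $\eps$.

\smallskip
\emph{Step 4: the final decay.}
For fixed $c,\delta>0$, \eqref{eq:W} and \eqref{eq:crude} give $R(t/2)\gtrsim1/t$ while $c\le C(t)\le q-\delta$. So crossing this range multiplies the time by a bounded factor. Hence $T\approx\eps^{-\gamma}$, and $C$ reaches any fixed $c>0$ by time $O(T)$.

Choose $c$ and $r<1$ such that $\nu'(x)\le rx$ on $[0,c]$ for all $\beta\le\beta_d$. By \eqref{eq:mct}, $\hat C(\lambda)\le1+\hat M(\lambda)\le O(T)+r\hat C(\lambda)$ for all $\lambda>0$. So $\tau_\alpha\asymp T$, and $A\le1+\tau_\alpha\lesssim T$. For $t\ge T$, \eqref{eq:W} and \eqref{eq:crude} now give $R(t)\gtrsim C(2t)/T$. Finally $C(2t)\ge C(t)^2$ by log-convexity.
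\end{proof}

For $1\le t\le8T$ set
\[
\Delta(t)=\max\big(t^{-a},(t/T)^b\big)\,.
\]
The two branches meet at $t\approx T_1$, where $\Delta\approx\sqrt\eps$. Therefore
\begin{equation}\label{eq:maxres}
\max_{1\le t\le8T}\frac t{\Delta(t)^3}\approx\max\big(T_1\eps^{-3/2},T\big)\approx\eps^{-z}\,.
\end{equation}

\begin{lemma}\label{lem:deriv}
We have $R(t)\approx\Delta(t)/t$ on $[1,8T]$. Moreover $M''(t)\gtrapprox\Delta(t)/t^2$ on $[1,T_*]\cup[T,8T]$, where $T_*=T$ if $b<1$, and $T_*\approx T_1$ if $b=1$.
\end{lemma}

\begin{proof}
Log-convexity gives $C(8T)\ge(q/2)^8$. So $R\asymp1/T$ on $[T,8T]$, by \eqref{eq:tail} and $R(t)\le1/t$. On $[0,8T]$ we then have
\[
M''=\nu'''(C)R^2+F|R'|\gtrsim T^{-2}+|R'|\,.
\]
Let $t=\eps^{-y}$ with $y\in(0,\gamma)\setminus\{\frac1{2a}\}$, and let $\eta$ be small. By convexity, $R(t)$ lies between the absolute slopes of the chords of $g$ over $[t\eps^\eta,t]$ and $[t,t\eps^{-\eta}]$. By \eqref{eq:gasymp}, both slopes are $\eps^{O(\eta)+o(1)}\Delta(t)/t$. Thus $R(t)\approx\Delta(t)/t$ for each such $y$. Since $R$ is monotone and the limiting exponent is continuous in $y$, the estimate is uniform on $[1,8T]$.

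In the same way, $|R'(t)|\ge(R(t)-R(t\eps^{-\eta}))/(t\eps^{-\eta})$. If $y<\frac1{2a}$ or $b<1$, then $R(t\eps^{-\eta})=o(R(t))$, and we get $M''(t)\gtrapprox\Delta(t)/t^2$. Monotonicity of $M''$ again gives uniformity. For $b=1$ we take $T_*=T_1\eps^\eta$, with $\eta\to0$ sufficiently slowly.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We estimate the supremum in \eqref{eq:var} from both sides. The upper bound is an estimate of effective resistance.

\begin{lemma}\label{lem:upper}
For $0<\lambda\le1/T$ and every admissible $f$, we have $\ell_\lambda(f)^2\lessapprox\eps^{-z}\,\cD_\lambda(f)$.
\end{lemma}

\begin{proof}
Write $\cD=\cD_\lambda(f)$. Consider the scales $S=2^{-n}T\in[1,T]$ and the intervals $I_S=[S,2S]$. Let $\|f\|_S^2$ be the mean of $f^2$ on $I_S$. For $S<S'$, let $d(S,S')^2$ be the mean of $(f(s)-f(t))^2$ on $I_S\times I_{S'}$. Then $|\|f\|_S-\|f\|_{S'}|\le d(S,S')$. If $2S'\le T_*$ or $S'=T$, then \eqref{eq:Jlower} and Lemma~\ref{lem:deriv} give
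\begin{equation}\label{eq:edge}
d(S,S')^2\lesssim\frac{\cD}{S^2S'R(2S)R(2S')M''(2S')}\lessapprox\frac{S'^2}{S\Delta(S)\Delta(S')^2}\,\cD\,.
\end{equation}

If $b<1$, link each scale $S<T$ to $S'=2S$. If $b=1$, link $S$ to $2S$ when $4S\le T_*$, and to $S'=T$ otherwise; in the latter case $\Delta(S)\approx S/T$. For every link, the right-hand side of \eqref{eq:edge} is $\approx S\Delta(S)^{-3}\cD$, which is $\lessapprox\eps^{-z}\cD$ by \eqref{eq:maxres}.

The links connect all the scales, and there are $O(\log(1/\eps))$ of them. Since $f(0)=0$, the first term of $\cD$ gives $\sup_{[0,4]}f^2\lesssim\cD$, which controls the smallest scale. Hence $\|f\|_S^2\lessapprox\eps^{-z}\cD$ for every $S$. Using $SR(S)\le1$, we obtain
\[
\int_0^{2T}MR|f|\,\de t\lessapprox(\eps^{-z}\cD)^{1/2}\,.
\]

For the tail, let $\bar f$ be the mean of $f$ on $I_T$, so that $|\bar f|\le\|f\|_T$. Apply \eqref{eq:Jlower} with $s\in I_T$, and use Jensen's inequality and $R(2T)\gtrsim1/T$. This gives
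\[
\int_{2T}^\infty e^{-\lambda t}M''R\,(f-\bar f)^2\,\de t\lesssim\cD/T\,.
\]
Log-convexity of $M$ gives $M''\ge(FR)^2/M$, and convexity of $\nu'$ gives $M\le FC$. By \eqref{eq:tail}, for $t\ge T$,
\[
\frac{M^2R}{M''}\le\frac{MC^2}R\lesssim TC\,.
\]
The integral of the left-hand side over $[2T,\infty)$ is therefore $O(T^2)$. By Cauchy--Schwarz,
\[
\int_{2T}^\infty e^{-\lambda t}MR|f|\,\de t\lesssim|\bar f|+(T\cD)^{1/2}\,.
\]
Since $T\lessapprox\eps^{-z}$, the lemma follows.
\end{proof}

For the lower bound we cut the network at a single scale.

\begin{lemma}\label{lem:lower}
Uniformly in $0<\lambda\le1$ and $2\le L\le T$,
\[
\lambda\hat\Phi(\lambda)\ge\nu(C(2L))-\eps^{-o(1)}\frac{\Delta(L)^3}{\lambda L}\,.
\]
\end{lemma}

\begin{proof}
Let $f$ equal $0$ on $[0,L]$ and $1$ on $[2L,\infty)$, and be linear in between. Insert $f/\lambda$ in \eqref{eq:var}. Use \eqref{eq:Hbound} and the identity $\lambda\int_0^\infty e^{-\lambda t}\nu(C)\de t=\nu(1)-\int_0^\infty e^{-\lambda t}MR\,\de t$. We get
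\[
\lambda\hat\Phi(\lambda)\ge\nu(1)-\int_0^\infty e^{-\lambda t}MR(1-f)^2\,\de t-\frac{\cD_\lambda(f)}\lambda\ge\nu(C(2L))-\frac{\cD_\lambda(f)}\lambda\,.
\]
It remains to show that $\cD_\lambda(f)\lessapprox\Delta^3/L$, where $\Delta=\Delta(L)$. Lemma~\ref{lem:deriv} and $a<1$ give
\[
R(L/2)\lessapprox\Delta/L\,,\qquad \int_0^LsR(s)\,\de s\lessapprox L\Delta\,.
\]
The first term of $\cD_\lambda(f)$ is at most $R(L)^2/L\lessapprox\Delta^2/L^3\le\Delta^3/L$. In the double integral only $s<2L$ and $t>L$ contribute. We split according to the size of $s$ and use \eqref{eq:jupper}.

If $s\le L/2$, then $\int_L^\infty J(s,t)\de t=\int_{L-s}^{L+s}j\lesssim sR(L/2)$. This range contributes at most a constant times
\[
R(L/2)^2\int_0^LsR(s)\,\de s\lessapprox\Delta^3/L\,.
\]

If $L/2\le s\le2L$, then
\[
\int_s^\infty J(s,t)\big(f(t)-f(s)\big)^2\de t\le\frac1{L^2}\int_0^Lu^2j(u)\,\de u+\int_L^{L+2s}j(u)\,\de u\lessapprox\Delta\,.
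\]
This range contributes $\lessapprox LR(L/2)^2\Delta\lessapprox\Delta^3/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The estimate for $\tau_\alpha$ is part of Proposition~\ref{prop:mct}. By Proposition~\ref{prop:var}, Lemma~\ref{lem:upper} and $\cH_\lambda\ge0$, for $\lambda\le1/T$ we have
\[
\hat\Phi(\lambda)\le\nu(1)\tau_\alpha+\sup_f\frac{\ell_\lambda(f)^2}{\cD_\lambda(f)}\lessapprox\eps^{-z}\,.
\]
Letting $\lambda\downarrow0$ gives $\tau_E\lessapprox\eps^{-z}$. Since $\Phi$ is nonincreasing, $\Phi(t)\le\tau_E/t$, and so $\Phi(\eps^{-z-\eta})\to0$.

For the lower bound it suffices to consider small $\eta>0$. Take $L=T_1$ if $b\ge\frac13$, and $L=\eps^{-\gamma+\eta/4}$ otherwise. In both cases $C(2L)\to q$ by \eqref{eq:gasymp} and monotonicity, and $\Delta(L)^3/L\lessapprox\eps^{z-\eta/4}$. With $\lambda=\eps^{z-\eta/2}$, Lemma~\ref{lem:lower} gives
\[
\lambda\hat\Phi(\lambda)\ge\beta_d^2\xi(q_d)-o(1)\,.
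\]
On the other hand, monotonicity gives $\lambda\hat\Phi(\lambda)\le\lambda t\,\nu(1)+\Phi(t)$ for every $t$. Taking $t=\eps^{-z+\eta}$ proves the second item of the theorem. The inequality $\tau_E\ge t\Phi(t)$ then completes the first item. The third item follows from the second and the definition of $t_{\rm mix}$.
\end{proof}

\end{document}
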